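\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\Rr}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\conorm}{\mathbf m}

\begin{document}

\title[Generic Hamiltonians on every energy surface]{Generic dynamics of $C^2$ Hamiltonian systems on every energy surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for a $C^2$-generic Hamiltonian on a compact symplectic manifold of dimension at least $4$, every regular energy surface either is partially hyperbolic or has zero Lyapunov exponents almost everywhere. In the first case the Oseledets splitting is globally dominated and the centre exponents vanish. In dimension $4$, every regular energy surface is either Anosov and ergodic or has zero exponents almost everywhere. This removes both the exceptional energies and the restriction on the dimension from a dichotomy of Bessa and Lopes Dias.
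\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Positive Lyapunov exponents are the usual sign of chaos in a conservative system, and one would like to know when they survive perturbation. In the $C^1$ topology the answer, foreseen by Ma\~n\'e~\cite{M}, is that they need the support of a uniform structure. Bochi~\cite{B1} proved that a generic area-preserving diffeomorphism is Anosov or has zero exponents almost everywhere. The symplectic theory in higher dimension was developed in~\cite{BV1,B2,ABW} and completed by Avila, Crovisier and Wilkinson~\cite{ACW}: a generic symplectomorphism has zero exponents almost everywhere, or is partially hyperbolic and ergodic. For volume-preserving flows see~\cite{Be,BR}.

An autonomous Hamiltonian defines a family of conservative flows, one for each energy. Bessa and Lopes Dias~\cite{BLD} showed that for a $C^2$-generic Hamiltonian in dimension $4$, the energy surfaces that obey the Ma\~n\'e--Bochi dichotomy form a dense set which is open mod $0$. As far as we know, this has remained the strongest result of its kind for Hamiltonian flows. It leaves room for exceptional energies, and one might expect some, since a generic one-parameter family usually contains non-generic members. We show that there are none, in any dimension.

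\medskip

Let $(M,\omega)$ be a compact symplectic manifold of dimension $2n+2\geq4$, possibly with boundary. As in~\cite{BLD}, $C^2(M,\Rr)$ is the space of $C^2$ functions that are constant on each component of $\partial M$, with the $C^2$ topology. By a \emph{regular energy surface} of $H$ we mean a connected component $\EE$ of a level set that contains no critical point and does not meet $\partial M$. It carries a finite invariant volume $\mu_\EE$. Partial hyperbolicity is recalled in section~\ref{ss:dom}; it includes the Anosov case.

\begin{maintheorem}\label{thm1}
For a $C^2$-generic $H\in C^2(M,\Rr)$, every regular energy surface $\EE$ satisfies exactly one of the following:
\begin{enumerate}
\item all Lyapunov exponents vanish $\mu_\EE$-a.e.;
\item $\EE$ has a partially hyperbolic splitting whose centre exponents vanish $\mu_\EE$-a.e., and $\mu_\EE$-a.e.\ orbit is dense in $\EE$.
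\end{enumerate}
Moreover, every Anosov energy surface of $H$ is ergodic. In particular, if $\dim M=4$, every regular energy surface is either Anosov and ergodic or has zero Lyapunov exponents almost everywhere.
\end{maintheorem}

The dichotomy comes from a statement about each gap in the spectrum $\lambda_1\geq\dots\geq\lambda_{2n}$ of the transversal linear Poincar\'e flow.

\begin{maintheorem}\label{thm2}
For a $C^2$-generic $H\in C^2(M,\Rr)$, every regular energy surface $\EE$ and every $1\leq p<2n$, either there is a dominated splitting of index $p$ over the whole of $\EE$, or $\lambda_p=\lambda_{p+1}$ holds $\mu_\EE$-a.e. Furthermore, the integrals $\int\lambda_i\,d\mu_\EE$, as functions of the Hamiltonian and the surface, are continuous at $(H,\EE)$.
\end{maintheorem}

Thus in dimension $4$ the mean exponent tends to zero when Anosov surfaces approach a regular surface that is not Anosov. Also, the regular energy surfaces of a generic $H$ fill a set of full measure in $M$. So the decomposition into dominated and zero-exponent parts, obtained in~\cite[Theorem 2]{BLD} for a dense set of Hamiltonians, holds for a residual set.

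We do not prove ergodicity of the partially hyperbolic surfaces that are not Anosov, which would be the analogue of~\cite{ABW}. We make no claim about surfaces containing equilibria, or about components of $\partial M$, whose orbits do not depend on $H$ up to parametrization. Related generic results of a topological nature are in~\cite{BRT,BFRV}.

The plan of mixing Oseledets directions inside long towers is due to Ma\~n\'e, Bochi and Viana. The new difficulty appears at the end of an interval of dominated energies. A perturbation has to be switched off there, and each intermediate surface must either lose its exponent or remain dominated. We therefore push the dominating space almost onto the dominated one, but never across it. This is done by a martingale of symplectic shears stopped at a barrier. Random walks with absorbing barriers were introduced into the subject by Bochi~\cite{B2}, and we realize the martingale by the lamination technique of convex integration~\cite{MS}. Other ways of lowering exponents within the Anosov class are found in~\cite{BKR,Er}. We also need to exclude proper dominated sets of positive measure at all energies at once. As in~\cite{ACW} we start from a theorem of Zhang~\cite{Z}. We replace the accessibility constructions of~\cite{DW,ACW} by a short argument with normal vectors and oscillating test functions, in the spirit of~\cite{Bony,Ev}.

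\medskip

After the preliminaries of section~\ref{s:prelim}, section~\ref{s:main} reduces the theorems to two propositions. The perturbations are built in section~\ref{s:pert}, and the propositions are proved in sections~\ref{s:fat} and~\ref{s:decay}.

\section{Preliminaries}\label{s:prelim}

\subsection{Basic notions}

Fix a compatible almost complex structure $J$ and the metric $\omega(\cdot,J\cdot)$. The field $X_H$ is defined by $\iota_{X_H}\omega=dH$, and its flow is $\varphi^t=\varphi_H^t$. At a regular point $x$, let $\NN_x\subset\ker dH(x)$ be the orthogonal complement of $X_H$ and $JX_H$. It is isomorphic to $\mathbb C^n$ with its standard metric and symplectic form. The \emph{transversal linear Poincar\'e flow}
\[
\Phi^t(x)=\Phi_H^t(x)\colon\NN_x\to\NN_{\varphi^t(x)}
\]
is $D\varphi^t(x)$ followed by orthogonal projection. It is a symplectic cocycle. Its exponents satisfy $\lambda_{2n+1-i}=-\lambda_i$, and those of $D\varphi^t$ are obtained by adding two zeros. We put $\lambda^{(q)}=\lambda_1+\dots+\lambda_q$. The measure $\mu_\EE$ is given by $\iota_Y\omega^{n+1}$ with $dH(Y)=1$; we do not normalize it.

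For a $C^1$ function $\rho$, define $\rho^\sharp(x)\in\NN_x$ by $\omega(\rho^\sharp(x),v)=d\rho(x)v$ for all $v\in\NN_x$. If $d\rho(x)X_H(x)=0$, then
\begin{equation}\label{sharp}
(\rho\circ\varphi^{-t})^\sharp(\varphi^t(x))=\Phi^t(x)\,\rho^\sharp(x).
\end{equation}
For $\xi\in\NN_x$ set $\Theta_\xi v=\omega(\xi,v)\xi$. The maps $\Id+s\Theta_\xi$ are symplectic shears. The $\Theta_\xi$ span the Lie algebra of $\Sp(\NN_x)$, which has dimension $b=n(2n+1)$.

\subsection{Bands of energy surfaces}

Let $\EE_0$ be a regular energy surface of $H_0$. There are a bounded open neighbourhood $\UU$ of $H_0$, a neighbourhood $O$ of $\EE_0$ and a compact interval $I$ with $H_0(\EE_0)$ in its interior, with the following property. For $H\in\UU$ and $e$ in a neighbourhood of $I$, the set $\EE_e=\EE_e(H)=O\cap H^{-1}(e)$ is a regular energy surface, and $\|dH\|$ is bounded away from zero on $O$, uniformly in $H$. We call $(\UU,O,I)$ a \emph{band}. The surface $\EE_e$ and its measure $\mu_e$ depend continuously on $(H,e)$.

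Since $C^2(M,\Rr)\times M$ is second countable, countably many bands contain all regular energy surfaces of all Hamiltonians. So it suffices to prove the theorems in one band, which we now fix. We write $W=W(H)=\bigcup_{e\in I}\EE_e$. Choose $C_0$ with $\|D\varphi_H^t\|\leq e^{C_0|t|}$ for $H\in\UU$. The letter $C$ denotes various constants that depend only on the band.

Uniformity in the energy will come from \emph{Dini's argument}: if a decreasing sequence of upper semicontinuous functions on a compact set has limit less than $c$ at every point, then one of its terms is less than $c$ everywhere. It applies to $e\mapsto\mu_e(Z_k)$ for decreasing compact sets $Z_k$.

\subsection{Dominated splitting}\label{ss:dom}

Write $\conorm(A)=\|A^{-1}\|^{-1}$. An invariant splitting $\NN=U\oplus F$ over a compact invariant set is \emph{dominated of index $p$} if $\dim U=p$ and $\|\Phi^t|F\|\leq K\vartheta^t\conorm(\Phi^t|U)$ for all $t\geq0$, with constants $K$ and $\vartheta<1$. Taking symplectic orthogonals shows that index $p$ is dominated if and only if index $2n-p$ is. We fix $1\leq p\leq n$, and \emph{dominated} will mean dominated of index $p$.

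Let $D_m(H)$ be the set of $x\in W$ for which there is a subspace $F\subset\NN_x$ of codimension $p$ such that, with $F_t=\Phi^t(x)F$,
\begin{equation}\label{dom}
\conorm\big(\Phi^m(\varphi^t(x))\colon\NN/F_t\to\NN/F_{t+m}\big)\geq2\,\|\Phi^m(\varphi^t(x))|F_t\|
\end{equation}
for all $t\in\Rr$. The set $\{(H,x):x\in D_m(H)\}$ is closed. We use the following standard facts; see~\cite[Appendix B]{BDV}, \cite{BG} and \cite[Theorem 11]{BV2}.

\begin{itemize}
\item[(D1)] By \eqref{dom}, the graph transform on complements of $F_t$ is a contraction. So $D_m(H)$ has a unique dominated splitting $U\oplus F$, continuous in $(H,x)$, with constants depending only on $m$ and the band. Conversely, every dominated compact invariant set lies in some $D_m(H)$.

\item[(D2)] The splitting refines to $\NN^u\oplus\NN^c\oplus\NN^s$, with $\NN^u=U$ and $\NN^c\oplus\NN^s=F$. Each bundle dominates the next, $\NN^u$ is uniformly expanded, $\NN^s$ is uniformly contracted, and $\NN^c$ is the symplectic orthogonal of $\NN^u\oplus\NN^s$. We write $\pi^u,\pi^c,\pi^s$ for the projections. The bundles $\NN^u,\NN^s$ lift to invariant bundles $E^u,E^s\subset T\EE$, and $E^u\oplus(\NN^c\oplus\Rr X_H)\oplus E^s$ is a partially hyperbolic splitting for $\varphi^1|\EE$. A dominated surface is called \emph{partially hyperbolic}, and \emph{Anosov} if $p=n$.

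\item[(D3)] Domination persists, with uniform constants, on nearby compact invariant sets of nearby Hamiltonians. In particular it is an open condition on $(H,e)$. A sequence of linear maps that is uniformly $\zeta$-close to $(\Phi^1(\varphi^j(x)))_{j\in\mathbb Z}$, with $x\in D_m(H)$ and $\zeta$ small, has a splitting of the same type at distance at most $K\zeta$, where $K$ depends only on $m$ and the band.

\item[(D4)] (Cone criterion.) The \emph{slope} of $u+v\in U\oplus F$ is $\|v\|/\|u\|$. Suppose that every orbit in $\EE$ can be cut into segments with lengths between two positive constants, and that splittings $U\oplus F$ with $\dim U=p$ and angles bounded below are given at the cut points. If each segment maps vectors of slope $\leq1$ to vectors of slope $\leq1/2$, then $\EE$ is dominated.
\end{itemize}

\subsection{Periodic points}

The next fact goes back to Robinson~\cite{R}. We recall the argument.

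\begin{lemma}\label{per}
There is a residual set $\mathfrak P\subset C^2(M,\Rr)$, whose $C^\infty$ elements are dense, such that for $H\in\mathfrak P$ the periodic points in regular energy surfaces form a set of Hausdorff dimension at most $2$.
\end{lemma}

\begin{proof}
Take a small compact disc $\Sigma$ transverse to a closed orbit, and $z\colon\Sigma\to\Rr^{2n}$ such that $(H,z)$ are coordinates. For nearby $H$, the fixed points of the first return map $R_H$ are the zeros of $z\circ R_H-z$. They form a curve if $0$ is a regular value, which is a $C^2$-open condition. It is also $C^\infty$-dense. Indeed, add to a smooth $H$ the function $a\cdot z$, $a\in\Rr^{2n}$, cut off in a short flowbox after $\Sigma$. The derivative of $z\circ R_H-z$ in $a$ is onto, so the transversality theorem applies.

The triples $(H,x,\tau)$, where $x$ has least period $\tau$ for $H$, form a second countable space. Hence countably many of these local conditions control all closed orbits. Apply Baire's theorem in $C^2$ and in $C^\infty$.
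\end{proof}

\section{Proof of the main theorems}\label{s:main}

\subsection{Integrated Lyapunov exponents}

For $0\leq q\leq2n$ and $T\in\mathbb N$, let
\[
\LE_q(H,e)=\int\lambda^{(q)}\,d\mu_e,\qquad
\LE_q^T(H,e)=\frac1T\int\log\|\wedge^q\Phi_H^T\|\,d\mu_e .
\]
The second function is continuous in $(H,e)$. By subadditivity, $\LE_q=\lim_T\LE_q^T=\inf_T\LE_q^T$, so $\LE_q$ is upper semicontinuous.

\subsection{Dominated sets and decay of the exponents}

\begin{proposition}\label{fat}
Let $m\in\mathbb N$ and $\eta>0$. Let $\mathfrak B(m,\eta)$ be the set of $H\in\UU$ for which there are $e\in I$ and a compact invariant set $\Lambda\subset D_m(H)\cap\EE_e$ such that
\begin{enumerate}
\item $\mu_e(\Lambda)\geq\eta$, and
\item $\EE_e$ is not dominated, or has a point at distance $\geq\eta$ from $\Lambda$.
\end{enumerate}
Then $\mathfrak B(m,\eta)$ is closed and nowhere dense in $\UU$.
\end{proposition}

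\begin{proposition}\label{decay}
Let $T\in\mathbb N$ and $\delta>0$. There is an open and dense set of $H\in\UU$ such that, for every $e\in I$, either $\EE_e$ is dominated or
\[
\LE_p(H,e)<\tfrac12\big(\LE_{p-1}^T(H,e)+\LE_{p+1}^T(H,e)\big)+\delta .
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{thm2}}

Intersect the sets of Proposition~\ref{decay} over all $T$, all rational $\delta$ and all $p\leq n$. For $H$ in this residual set, if $\EE_e$ is not dominated of index $p$, then
\[
\int(\lambda_p-\lambda_{p+1})\,d\mu_e=2\LE_p-\LE_{p-1}-\LE_{p+1}\leq0 .
\]
So $\lambda_p=\lambda_{p+1}$ almost everywhere. The indices $p>n$ follow by symmetry.

If index $q$ is dominated, then $\LE_q=\int\log|\det(\Phi^1|U)|\,d\mu_e$ is continuous near $(H,e)$. Also $\LE_0=\LE_{2n}=0$. For any other $q$, we have just shown that $\LE_q(H,e)$ is the linear interpolation between the two nearest of these indices. Since $q\mapsto\LE_q$ is always concave, $\LE_q$ is lower semicontinuous at $(H,e)$, hence continuous there. \qed

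\subsection{Proof of Theorem~\ref{thm1}}

Let $H$ be as in Theorem~\ref{thm2}, and outside $\mathfrak B(m,1/k)$ for all $m$, $k$ and $p$. If no index is dominated on $\EE$, all exponents are equal, hence zero. Otherwise let $p\leq n$ be the largest dominated index. If $p<n$, then $\lambda_{p+1}=\dots=\lambda_{2n-p}$, and by symmetry these centre exponents vanish. The points whose orbits avoid a given non-empty open subset of $\EE$ form a compact invariant set, which is null by Proposition~\ref{fat}. So almost every orbit is dense.

For ergodicity, take $p=n$, $m\in\mathbb N$, $\eta>0$ and $g\in C^0(M)$. Consider the $H\in\UU$ for which some $e\in I$ satisfies $\EE_e\subset D_m(H)$ and
\[
\inf_{T\geq1}\Big\|\frac1T\int_0^Tg\circ\varphi^t\,dt-\frac1{\mu_e(\EE_e)}\int g\,d\mu_e\Big\|_{L^2(\mu_e)}\geq\eta .
\]
This set is closed. It contains no smooth $H$, because smooth volume-preserving Anosov flows are ergodic~\cite{A}. So it is nowhere dense. Remove these sets for all $m$, rational $\eta$ and a countable dense set of functions $g$. \qed

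\section{Perturbing the Hamiltonian}\label{s:pert}

In this section $H\in\UU$ is smooth.

\subsection{Flowboxes and tame sets}

A \emph{transversal} $\Sigma$ is a small smooth open disc of codimension one in $O$, transverse to $X_H$. We call $(\Sigma,N)$ a \emph{flowbox} if $(t,y)\mapsto\varphi^t(y)$ embeds $[0,N]\times\Sigma$. Functions on $\Sigma$ are extended so as to be constant along orbits. In a flowbox $\mu_e=dt\times\nu_e$, where the flux $\nu_e$ is a smooth measure on $\Sigma\cap\EE_e$. We identify $T_y(\Sigma\cap\EE_e)$ with $\NN_y$ by projecting along $X_H$, and we fix a unitary trivialization of $\NN$ over $\Sigma$.

Let $P$ be smooth, $C^1$-small and compactly supported in the interior of the flowbox. The orbit of $H+P$ that enters at $y\in\Sigma$ leaves at a point $\varphi_H^N(G(y))$. We call this orbit segment a \emph{passage}, and $G$ the \emph{transition map}. It is a diffeomorphism of $\Sigma$ that preserves $H$ and every $\nu_e$. The transversal linear Poincar\'e flow along the passage is
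\begin{equation}\label{passage}
\Phi_H^N(G(y))\circ DG(y),
\end{equation}
where $DG(y)\in\Sp(2n)$ denotes the derivative along the energy level. For perturbations supported in successive time intervals, the transition maps compose.

A relatively compact Borel subset of a transversal is \emph{tame} if its boundary is $\nu_e$-null for \emph{every} $e\in I$. Euclidean balls in coordinates of the form $(H,z)$ are tame. Tameness is preserved by finite unions, intersections and differences, by holonomies along the flow, and by transition maps. By Dini's argument, a tame open set $B$ contains tame open sets $B'\Subset B$ with $\sup_{e\in I}\nu_e(B\setminus B')$ arbitrarily small.

\subsection{Hamiltonian local perturbation}

Let $(\Sigma,N)$ be a flowbox. Take $\ell\in C^\infty(\Sigma)$, $\chi\in C_c^\infty(\Sigma)$, $\beta\in C_c^\infty(0,N)$ with $\int\beta=1$, and a smooth periodic function $g$. The associated \emph{wave} of length $r$ is
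\[
P_r=r^2\beta(t)\,\chi\,g(\ell/r).
\]

\begin{lemma}\label{wave}
As $r\to0$, we have $\|P_r\|_{C^1}\to0$ and
\[
\|P_r\|_{C^2}\leq C\sup|g''|\,\sup\big(|\beta\chi|\,\|d\ell\|^2\big)+o(1).
\]
The transition map $G_r$ is the identity outside $\operatorname{supp}\chi$. Uniformly in $y$, the passage time tends to $N$, $G_r(y)\to y$, and
\[
DG_r(y)=\Id+\chi(y)\,g''(\ell(y)/r)\,\Theta_{\ell^\sharp(y)}+o(1).
\]
\end{lemma}

\begin{proof}
The bounds on $P_r$ follow by differentiation. In the coordinates $(t,y)$ we have $X_H=\partial_t$, and $X_\ell$ does not depend on $t$ because $\ell$ is a first integral. Moreover,
\[
X_{P_r}=r\beta\chi g'(\ell/r)X_\ell+O(r^2),\qquad
DX_{P_r}=\beta\chi g''(\ell/r)\,X_\ell\otimes d\ell+O(r).
\]
So during a passage $y$ moves by $O(r)$ and $\dot t=1+O(r)$. Since $d\ell(X_H)=d\ell(X_\ell)=0$, the phase $\ell/r$ also moves only by $O(r)$. Up to $O(r)$, the matrix of the variational equation is therefore $\beta(t)$ times the constant matrix $A=(\chi g''(\ell/r)X_\ell\otimes d\ell)(y)$. As $A^2=0$, the solution at the exit is $\Id+A+O(r)$. Finally, $X_\ell\otimes d\ell$ induces $\Theta_{\ell^\sharp}$ on $\NN_y$.
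\end{proof}

\subsection{Realizing martingales of shears}

\begin{definition}
An \emph{$\epsilon$-strategy of length $N$ at $x$} consists of times $0\leq t_1<\dots<t_k\leq N-1$, at least $1/b$ apart, and a random sequence
\[
S_0=\Id,\qquad S_j=(\Id+s_j\Theta_{\xi_j})S_{j-1}\in\Sp(\NN_x)
\]
of the following kind. The previous moves determine a vector $\xi_j$ with $\|\Phi^{t_j}(x)\xi_j\|=1$, and two numbers $-\epsilon\leq s_j^-\leq0\leq s_j^+\leq\epsilon$. Then $s_j\in\{s_j^-,s_j^+\}$ is drawn with conditional mean zero. We allow $s_j^\pm=0$.

The \emph{outcome} is $S_*=S_k$. The \emph{skeleton} is the union of $\{\Id\}$ and of the segments $\{(\Id+s\Theta_{\xi_j})S_{j-1}:s_j^-\leq s\leq s_j^+\}$, over all $j$ and all histories.
\end{definition}

The next lemma realizes a strategy on all energy levels simultaneously. It is essential that the derivative is controlled at every point, including those where the perturbation is cut off.

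\begin{lemma}\label{realize}
Consider an $\epsilon$-strategy of length $N$ at a non-periodic point $x$, a neighbourhood $\ZZ$ of its skeleton, a continuous function $\Psi\colon\Sp(\NN_x)\to\Rr$ and $\delta>0$. Every sufficiently small transversal $\Sigma$ through $x$ has the following property. For each tame open $B\subset\Sigma$ and each $\eta>0$ there is a smooth $P$, compactly supported in $\varphi^{(0,N)}(B)$, with $\|P\|_{C^2}\leq C\epsilon$, such that
\begin{enumerate}
\item $DG(y)\in\ZZ$ for all $y\in B$;
\item $\int_B\Psi(DG)\,d\nu_e\leq\big(\mathbb E\,\Psi(S_*)+\delta\big)\nu_e(B)+\eta$ for all $e\in I$.
\end{enumerate}
\end{lemma}

Here ``sufficiently small'' means contained in a small neighbourhood of $x$ within a given transversal.

\begin{proof}
The histories form a finite tree. Fix a small $\delta'>0$. Consider a node $v$ with a non-trivial move, with time $t_j$, vector $\xi$, values $s^\pm$ and probabilities $\kappa^\pm$.

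The unit covector $\omega(\Phi^{t_j}(x)\xi,\cdot)$ annihilates $X_H$. So it is the differential at $\varphi^{t_j}(x)$ of a first integral $\ell$, and $\ell^\sharp(x)=\xi$ by \eqref{sharp}. If $\Sigma$ is small, then $\|d\ell\|\leq C$ on $\varphi^{[t_j,t_j+1/b]}(\Sigma)$, the functions $H$ and $\ell$ are part of a coordinate system on $\Sigma$, and $\|\Theta_{\ell^\sharp}-\Theta_\xi\|<\delta'$ on $\Sigma$. Choose $\beta$ supported in $(t_j,t_j+1/b)$ with $0\leq\beta\leq2b$. Since the move has mean zero, there is a $1$-periodic $g$ with $s^-\leq g''\leq s^+$, such that $g''=s^\pm$ on open intervals $J^\pm\subset(0,1)$ of length at least $\kappa^\pm-\delta'$.

We attach tame open sets $B_v$ to the nodes, starting with $B$ at the root. A trivial move passes its set on unchanged. Otherwise, given $B_v$ and a small $\eta'>0$, choose a tame open $B'\Subset B_v$ with $\nu_e(B_v\setminus B')<\eta'$ for all $e\in I$. Choose $\chi\in C_c^\infty(B_v)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B'$. Insert the wave $P_r$, and give the two children of $v$ the sets
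\[
B_{v^\pm}=G_r\big(B'\cap\{\ell/r\in J^\pm+\mathbb Z\}\big).
\]
These are disjoint tame open subsets of $B_v$. As $r\to0$, the phase $\ell/r$ equidistributes mod $1$ on $B'$ with respect to $\nu_e$, uniformly in $e$. This is clear for coordinate cubes, and $B'$ differs from a finite union of cubes only inside an arbitrarily small neighbourhood of $\partial B'$. We take $r$ so small that the errors in Lemma~\ref{wave} are less than $\delta'$ and $\epsilon$, and that
\[
\nu_e(B_{v^\pm})\geq(\kappa^\pm-\delta')\nu_e(B_v)-2\eta'\qquad(e\in I).
\]

Let $P$ be the sum of all these waves. Their supports are disjoint, so $\|P\|_{C^2}\leq C\epsilon$. An orbit entering $B$ follows a branch of the tree until it reaches a leaf or fails to enter the set of a child. After that it meets no further wave. At each node it picks up a factor $O(\delta')$-close to $\Id+s\Theta_\xi$ with $s\in[s^-,s^+]$, and $s=s^\pm$ if it enters $B_{v^\pm}$. Hence $DG(y)$ is $O(\delta')$-close to the skeleton, and $O(\delta')$-close to the corresponding outcome if the orbit reaches a leaf. A leaf of probability $\kappa$ is reached by a set of flux at least $(\kappa-O(\delta'))\nu_e(B)-O(\eta')$. The implied constants depend only on the strategy, and $\Psi$ is bounded and uniformly continuous near the skeleton. Both claims follow by taking $\delta'$, and then $\eta'$, small.
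\end{proof}

\section{Proof of Proposition~\ref{fat}}\label{s:fat}

\subsection{Normal vectors}

Let $\Lambda$ be a compact invariant subset of an energy surface $\EE$. A \emph{normal vector} to $\Lambda$ is a vector $\rho^\sharp(x)$, where $\rho$ is $C^1$ and $\rho|\Lambda$ has a local maximum at $x\in\Lambda$. Subtracting the squared distance to $x$ makes the maximum strict. Normal vectors have three properties.

\begin{itemize}
\item[(N1)] They form a $\Phi^t$-invariant set. This follows from \eqref{sharp}, since $d\rho(x)X_H(x)=0$.
\item[(N2)] If $H_k\to H$ in $C^1$ and $\Lambda_k\to\Lambda$ in the Hausdorff metric, each normal vector to $\Lambda$ is a limit of normal vectors to $\Lambda_k$. Indeed, a strict local maximum on $\Lambda$ is approached by local maxima on $\Lambda_k$.
\item[(N3)] Non-zero normal vectors exist at a dense set of points of the boundary of $\Lambda$ in $\EE$. To see this, take in a chart the point of $\Lambda$ nearest to a point of $\EE\setminus\Lambda$.
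\end{itemize}

The conditions on $(H,\Lambda)$ in Proposition~\ref{fat} are closed. So is the additional condition that all normal vectors to $\Lambda$ lie in $\NN^c$, by (N2) and (D1). Let $\YY$ be the set of pairs satisfying all of them. The space of compact subsets of $M$ is compact, so $\mathfrak B(m,\eta)$ and the projection of $\YY$ to $\UU$ are closed.

We use the following theorem of Zhang~\cite[Corollary B]{Z}. \emph{Let a $C^2$ diffeomorphism of a closed connected manifold preserve an absolutely continuous probability whose support is partially hyperbolic, with $E^u$ and $E^s$ non-trivial. Then the support contains the strong stable and strong unstable manifolds of all its points.}

Let $H\in\mathfrak B(m,\eta)$ be smooth. Replace $\Lambda$ by the support of $\mu_e|\Lambda$, and apply the theorem to $\varphi^1|\EE_e$. If $\rho|\Lambda$ has a local maximum at $x$, then $d\rho(x)$ vanishes on $E^u$, $E^s$ and $X_H$. Thus $\rho^\sharp(x)\in\NN^c$ by (D2), and $(H,\Lambda)\in\YY$. Since smooth functions are dense, it remains to show that the projection of $\YY$ is meagre.

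Note that $\Lambda\neq\EE_e$ for pairs in $\YY$. If $p=n$, then $\NN^c=0$, and (N3) shows that $\YY$ is empty. This settles dimension $4$. For $p<n$, Lemma~\ref{per} and second countability reduce the proposition to the next lemma.

\subsection{Tilting the normal vectors}

\begin{lemma}
Let $p<n$. Every $(H,\Lambda)\in\YY$ with $H\in\mathfrak P$ has a closed neighbourhood $\VV$ in $\YY$ whose projection to $\UU$ is nowhere dense.
\end{lemma}

\begin{proof}
By (D3), all compact invariant sets near $\Lambda$ of Hamiltonians near $H$ have splittings as in (D2), with uniform constants. Below, $\vartheta<1$ and the various constants $K$ depend only on these and on the band. Fix a large integer $T$, to be determined by them at the end.

\emph{Choice of $\VV$.} The points of $\EE_e$ with period at most $2T$ form a closed set of Hausdorff dimension at most $2$. This set is null and does not disconnect $\EE_e$, since $\dim\EE_e\geq5$. As $\Lambda$ has positive measure and $\Lambda\ne\EE_e$, this set cannot contain the boundary of $\Lambda$. By (N3), there is a unit normal vector $w_0=\rho^\sharp(x)\in\NN_x^c$ at a point $x$ that is non-periodic or has period greater than $2T$.

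Let $\xi_0$ be the sum of $\pi^c(Jw_0)$ and of unit vectors in $\NN_x^u$ and $\NN_x^s$. Then $\|\xi_0\|\leq K$ and $|\omega(\xi_0,w_0)|=1$. Take a small closed transverse disc $\Sigma$ centred at $x$, such that the flow embeds $[-T,T]\times\Sigma$ and $x$ is the only maximum of $\rho$ on $\Lambda\cap\Sigma$. Take $\ell\in C^\infty(\Sigma)$ with $d\ell(x)=\omega(\xi_0,\cdot)$ on $T_x\Sigma$. From now on $\rho$ and $\ell$ are regarded as functions on $\Sigma$, extended along the orbits of the Hamiltonian under consideration. We may assume $\|d\ell\|\leq K$ on $\varphi^{[0,1]}(\Sigma)$. Let $\chi$ be supported in the interior of $\Sigma$, with $0\leq\chi\leq1$ and $\chi=1$ near $x$.

Suppose that $H_1$ is close to $H$, and that $\Lambda_1$ is a compact invariant set of $H_1$ close to $\Lambda$. The embedding and the bound on $d\ell$ persist. Any maximum $x_1$ of $\rho$ on $\Lambda_1\cap\Sigma$ is close to $x$. Hence $\chi=1$ near $x_1$, and $w=\rho^\sharp(x_1)$ and $\xi=\ell^\sharp(x_1)$ satisfy
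\begin{equation}\label{nondeg}
\|w\|,\|\xi\|\leq K,\qquad \|\pi^u\xi\|,\ \|\pi^s\xi\|,\ |\omega(\xi,w)|\geq\tfrac12 .
\end{equation}
Let $\VV$ be the intersection of $\YY$ with a closed product neighbourhood of $(H,\Lambda)$ on which all this holds. Its projection is closed.

\emph{The perturbation.} Suppose that the projection has a smooth interior point $H_1$. Fix a small $\zeta>0$ and $\beta\in C_c^\infty(0,1)$ with $0\leq\beta\leq2$ and $\int\beta=1$. In the flowbox of $H_1$ over $\Sigma$, put
\[
H_r=H_1-\zeta r^2\beta(t)\,\chi\cos(\ell/r).
\]
For small $r$ we have $\|H_r-H_1\|_{C^2}\leq K\zeta$, so there are sets $\Lambda_r$ with $(H_r,\Lambda_r)\in\VV$. Along a sequence $r\to0$ they converge to a set $\Lambda_1$. It is invariant for $H_1$, because $H_r\to H_1$ in $C^1$.

Let $y_r\in\Lambda_r$ converge to $y$. Along a subsequence, the maps $\Phi^1_{H_r}(\varphi^j_{H_r}(y_r))$ converge, for each $j\in\mathbb Z$, to maps $B_j$. By Gronwall's inequality these are $K\zeta$-close to $A_j=\Phi^1_{H_1}(\varphi^j_{H_1}(y))$. The splittings converge to that of the sequence $(B_j)$. By (D3) we obtain:
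\begin{itemize}
\item[$(*)$] if $v$ is a limit of normal vectors to $\Lambda_r$ at $y_r$, then all its forward and backward iterates under $(B_j)$ lie within angle $K\zeta$ of the centre bundle of $H_1$.
\end{itemize}
By (N2), every normal vector to $\Lambda_1$ is therefore within angle $K\zeta$ of $\NN^c$. But a vector outside $\NN^c$ approaches $\NN^u$ or $\NN^s$ under forward or backward iteration. So (N1) implies that all normal vectors to $\Lambda_1$ lie in $\NN^c$. In particular $w\in\NN^c$.

\emph{The contradiction.} Subtract from $\rho$ the squared distance to $x_1$, so that $x_1$ is its only maximum on $\Lambda_1\cap\Sigma$. Let $y_r$ maximize $\rho-\zeta r\cos(\ell/r)$ on $\Lambda_r\cap\Sigma$. Then $y_r\to x_1$, and we may assume that $\ell(y_r)/r\to\theta$ mod $2\pi$. The corresponding normal vectors converge to
\[
w^-=w+\zeta\sin\theta\,\xi .
\]
For $y=x_1$ we have $B_j=A_j$ when $-T\leq j<T$ and $j\ne0$, since these orbit segments avoid the support of the wave. Lemma~\ref{wave} gives $B_0=A_0(\Id+\zeta\cos\theta\,\Theta_\xi)$. Thus $B_0w^-=A_0w^+$, where
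\[
w^+=w+\zeta\big(\sin\theta+\omega(\xi,w)\cos\theta\big)\xi .
\]
By $(*)$, both $\Phi_{H_1}^{-T}w^-$ and $\Phi_{H_1}^Tw^+$ are within angle $K\zeta$ of $\NN^c$. Returning to time $0$ and using domination, we get
\[
\|\pi^sw^-\|\leq K\vartheta^T\zeta,\qquad\|\pi^uw^+\|\leq K\vartheta^T\zeta .
\]
Since $w\in\NN^c$, these inequalities and \eqref{nondeg} give $|\sin\theta|+|\cos\theta|\leq K\vartheta^T$. This is impossible if $T$ was chosen large enough.
\end{proof}

\section{Proof of Proposition~\ref{decay}}\label{s:decay}

Openness follows from (D3), the upper semicontinuity of $\LE_p$ and the compactness of $I$. We prove density.

\subsection{Local}

We begin with a form of Ma\~n\'e's exchange of directions; compare~\cite{B1,BV1}. We need it for an arbitrary complement of $F$.

\begin{lemma}\label{exchange}
For each $\epsilon>0$ there is $m=m(\epsilon)$ with the following property. Let $H\in\UU$ and $y\in W$. Suppose that $F\subset\NN_y$ has codimension $p$ and violates \eqref{dom} at time $t=u$, and let $U'$ be any complement of $F$. Put $l=(m+1)b$. Then there are $s_1,\dots,s_l\in[-\epsilon,\epsilon]$ and $\xi_1,\dots,\xi_l\in\NN_y$, with $\|\Phi^{u+(i-1)/b}(y)\xi_i\|=1$, such that
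\[
(\Id+s_l\Theta_{\xi_l})\cdots(\Id+s_1\Theta_{\xi_1})U'\cap F\neq\{0\}.
\]
\end{lemma}

\begin{proof}
We may assume $u=0$. Choose a basis of the Lie algebra of $\Sp(2n)$ consisting of maps $\Theta_\xi$. By the inverse function theorem, every symplectic map near $\Id$ is a product of $b$ small shears. Hence there is a small $\sigma>0$ such that two lines in $\NN_{\varphi^j(y)}$, making an angle of sine at most $\sigma$, can be mapped one to the other by $b$ shears with unit vectors and coefficients at most $e^{-2C_0}\epsilon$. We call this a \emph{turn} at time $j$. We pull its shears back to $\NN_y$ and assign them the times $j,j+1/b,\dots,j+(b-1)/b$. After normalizing the vectors, the coefficients are at most $\epsilon$. So it suffices to bring a line of $U'$ into $F$ by turns at times $0,\dots,m$.

If the angle between $\Phi^jU'$ and $F_j$ has sine at most $\sigma$ for some $0\leq j\leq m$, one turn is enough. Assume that this never happens. Since \eqref{dom} fails, there are unit vectors $v\in U'$ and $w\in F$ whose iterates $v_j=\Phi^jv$ and $w_j=\Phi^jw$ satisfy $\|v_m\|\leq2\|w_m\|/\sigma$. Moreover, $\|v_j+zw_j\|\geq\sigma|z|\,\|w_j\|$ for all $z\in\Rr$.

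Set $z_j=\sigma^2(1+\sigma^2)^j$. At time $0$ turn the line of $v$ to that of $v+z_0w$. At time $0<j<m$ turn the line of $v_j+z_{j-1}w_j$ to that of $v_j+z_jw_j$. The sine of this angle is at most
\[
\sigma^2z_{j-1}\|w_j\|/\|v_j+z_{j-1}w_j\|\leq\sigma .
\]
At time $m$, the angle between $v_m+z_{m-1}w_m$ and $w_m$ has sine at most $2/(\sigma z_{m-1})$. This is at most $\sigma$ when $m$ is large, and a last turn finishes the proof.
\end{proof}

Given a splitting $\NN_y=U\oplus F$ with projection $\pi_U$ along $F$, define
\[
a(S)=\det(\pi_US|_U).
\]
It vanishes exactly when $SU$ meets $F$ non-trivially. Since $\Theta_\xi$ has rank one, $a((\Id+s\Theta_\xi)S)$ is an affine function of $s$.

\begin{lemma}\label{game}
Let $m=m(\epsilon)$, and suppose that $F$ violates \eqref{dom} at arbitrarily large times. Given $\kappa>0$, there are $L$ and $K$ such that for every $\tau\in(0,1)$ there is an $\epsilon$-strategy of length $L$ at $y$ with the following properties:
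\begin{enumerate}
\item $\|S\|\leq K$ and $a(S)\geq\tau$ for all $S$ in the skeleton;
\item $a(S_*)=\tau$ with probability at least $1-\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $h$ with $(1-2^{-l})^h\leq\kappa$. Choose $h$ disjoint windows $[u,u+m+1]\subset[0,\infty)$ such that \eqref{dom} fails at each $u$, and let $L$ exceed their right endpoints by $1$. None of this depends on $\tau$, so there is a bound $K$ independent of $\tau$.

Suppose that the current matrix $S$ has $a(S)>\tau$ at the beginning of a window. Lemma~\ref{exchange}, with $U'=SU$, gives a plan of $l$ shears leading to $a=0$. At the $i$-th step of the plan, consider the values of $a$ after the moves $s_i$ and $-s_i$.

If both exceed $\tau$, choose between the two moves with equal probability. Continue with the plan after $s_i$, and otherwise wait for the next window.

If not, exactly one of the values is at most $\tau$, because $a$ is affine in $s$. Shorten that move so that it leads to $a=\tau$, and choose between the two moves with mean zero. The shortened move has probability at least $1/2$. If it is chosen, stop for good. Otherwise wait for the next window.

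By construction $a\geq\tau$ on the skeleton. The plan ends at $a=0$, so a history that keeps following it must reach the second case. Hence in each window we stop with conditional probability at least $2^{-l}$.
\end{proof}

Now fix a smooth $H\in\UU\cap\mathfrak P$, numbers $T\in\mathbb N$, $\delta\in(0,1)$, $Q\geq1$, $\epsilon>0$, and $m=m(\epsilon)$. Fix also a continuous $\psi\colon O\to[0,1]$ equal to $1$ on $D_m(H)$. Define the continuous function
\begin{equation}\label{f}
f=\frac1{2T}\Big(\log\|\wedge^{p-1}\Phi^T\|+\log\|\wedge^{p+1}\Phi^T\|\Big)+C_0\psi+2\delta .
\end{equation}
It satisfies $|f|\leq C$.

\begin{lemma}\label{good}
For every $e\in I$ and $\mu_e$-a.e.\ $x$, there are arbitrarily large $N$ and $\epsilon$-strategies of length $N$ at $x$ such that:
\begin{enumerate}
\item $\mathbb E\log\|\wedge^p(\Phi^N(x)S_*)\|<\int_0^Nf(\varphi^t(x))\,dt$;
\item if $\EE_e$ is dominated, then for every $S$ in the skeleton, $\Phi^N(x)S$ maps vectors of slope $\leq Q$ to vectors of slope $<1/(2Q)$, relative to the dominated splitting.
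\end{enumerate}
\end{lemma}

\begin{proof}
We show that for almost every $y$ and all large $k$ there is such a strategy with $N=2k$ at $x=\varphi^{-k}(y)$. The measure of the set of suitable $y$ then tends to $\mu_e(\EE_e)$ as $k\to\infty$. By invariance the same holds for the set of suitable $x$, which proves the lemma.

At $y$, put $\gamma=\lambda_p-\lambda_{p+1}\leq2C_0$ and
\[
\bar\lambda=\tfrac12(\lambda^{(p-1)}+\lambda^{(p+1)})=\lambda^{(p)}-\gamma/2 .
\]
By subadditivity and Birkhoff's theorem, the average of $f$ over $\varphi^{[-k,k]}(y)$ converges to a limit which is at least $\bar\lambda+2\delta$, and at least $\lambda^{(p)}+2\delta$ if $y\in D_m(H)$. So if $\gamma\leq\delta$ or $y\in D_m(H)$, the strategy with no moves works.

Otherwise let $\NN_y=U\oplus F$ be the Oseledets splitting of index $p$. It coincides with the dominated splitting if $\EE_e$ is dominated. Since $y\notin D_m(H)$, the space $F$ violates \eqref{dom} on an open set of times. By Poincar\'e recurrence, for almost every such $y$ it does so at arbitrarily large times. Apply Lemma~\ref{game} with
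\[
\kappa=\delta/\gamma,\qquad\tau=e^{-k(\gamma-\delta)}.
\]
Put $A_-=\Phi^k(x)$ and $A_+=\Phi^k(y)$, and transport the strategy to $x$ by conjugating with $A_-$. The products to be estimated are then $A_+SA_-$, where $\|S\|\leq K$ and $K$ does not depend on $k$.

The bundle $\wedge^p\NN$ is the invariant sum of the line $\wedge^pU$, with exponent $\lambda^{(p)}$, and of the span of the $p$-vectors having a factor in $F$, with top exponent $\lambda^{(p)}-\gamma$. The angle between them is subexponential along the orbit. The entry of $\wedge^pS$ from $\wedge^pU$ to itself is $a(S)$. Therefore
\[
\|\wedge^p(A_+SA_-)\|\leq e^{o(k)}\big(a(S)\,e^{2k\lambda^{(p)}}+e^{k(2\lambda^{(p)}-\gamma)}\big).
\]
The logarithm is at most $2k(\bar\lambda+\delta/2)+o(k)$ when $a(S)=\tau$, and at most $2k(\bar\lambda+\gamma/2)+o(k)$ in any case. Its expectation is thus at most $2k(\bar\lambda+\delta)+o(k)$. This gives (1).

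For (2), a vector of slope at most $Q$ is mapped by $A_-$ to a vector $u+v\in U\oplus F$ of slope at most $e^{-k\gamma+o(k)}$, which is $o(\tau)$. On the skeleton, $a(S)\geq\tau$ and $\|S\|\leq K$. Hence $\conorm(\pi_US|_U)\geq c\tau$, with $c>0$ independent of $k$. It follows that $\|\pi_US(u+v)\|\geq c\tau\|u\|/2$ for large $k$. So $S(u+v)$ has slope $O(1/\tau)$. After $A_+$ the slope is at most $\tau^{-1}e^{-k\gamma+o(k)}=e^{-k\delta+o(k)}$, which tends to zero.
\end{proof}

\subsection{Global}

We need a Rokhlin-type lemma that holds for all energies at once.

\begin{lemma}\label{cover}
Let $H\in\UU\cap\mathfrak P$ be smooth. Let $(\Sigma_\alpha,N_\alpha)$ be a family of flowboxes with $N_\alpha\geq1/\delta>1$, such that $V=\bigcup_\alpha\varphi^{(-1,0)}(\Sigma_\alpha)$ has full $\mu_e$-measure for every $e\in I$. Then there are finitely many tame open sets $B_i\subset\Sigma_{\alpha_i}$ whose \emph{tubes} $\varphi^{(0,N_{\alpha_i})}(B_i)$ are pairwise disjoint and cover all but measure $C\delta$ of $\EE_e$, for every $e\in I$.
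\end{lemma}

\begin{proof}
By Dini's argument there is a continuous $h\colon O\to[0,1]$, equal to $1$ outside a compact subset of $V$, with $\int h\,d\mu_e<\delta$ for all $e\in I$. Keep only finitely many $\alpha$, enough to cover that compact subset. Let $N$ be the largest $N_\alpha$ and put $L=(N+1)/\delta$. The points of $W$ with period at most $L$ form a compact set that is null for every $\mu_e$. So there is a compact $Y\subset W$ disjoint from it, with $\mu_e(\EE_e\setminus Y)<\delta$ for all $e\in I$.

\emph{A section with long return times.} Choose tame sets $\Delta_1,\dots,\Delta_k$ in transversals, such that every orbit in $Y$ meets one of them and no orbit meets the same $\Delta_j$ twice within time $L$. We define tame sets $\Gamma_j\subset\Delta_j$ inductively. For $i<j$, by compactness, finitely many holonomies with tame domains account for all orbit segments of length at most $L$, in either direction, between $\Delta_j$ and $\Delta_i$. Remove from $\Delta_j$ the preimages of $\Gamma_i$ under these holonomies, for all $i<j$, and call the result $\Gamma_j$. The orbit of each removed point meets an earlier $\Gamma_i$. Thus every orbit through $Y$ meets $\Gamma=\bigcup_j\Gamma_j$, and successive visits are more than $L$ apart.

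For each $e\in I$, $\nu_e$-almost every $y\in\Gamma$ has a finite return time $R(y)>L$, and its orbit avoids the boundaries of all the $\Gamma_j$. Near such a point, $R$ is continuous. The segments $\varphi^{[0,R(y))}(y)$ are pairwise disjoint and cover $Y$ up to a $\mu_e$-null set.

\emph{Packing the segments.} For such a $y$, select disjoint closed intervals in $(0,R(y))$ as follows. Take the first time $t$ after the previous interval at which the orbit crosses some $\Sigma_\alpha$, and select $[t,t+N_\alpha]$. Stop when this interval does not fit. If a time $u$ is left uncovered, then $h(\varphi^u(y))=1$, or a selected interval begins before $u+1$ and after $u$, or $u>R(y)-N-1$. There are at most $\delta R(y)$ selected intervals. So the uncovered time is less than
\[
\int_0^{R(y)}h(\varphi^t(y))\,dt+2\delta R(y).
\]
The selected intervals continue to a tame open neighbourhood of $y$ in $\Gamma$, where they remain disjoint and this strict inequality persists.

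Countably many such neighbourhoods cover all these points $y$. Make them disjoint by taking successive differences and interiors. This loses only a set that is null for every $\nu_e$. Flowing them to the beginning of each selected interval, we obtain countably many disjoint tubes with tame bases. By integration, they leave uncovered a measure less than $2\delta+2\delta\mu_e(\EE_e)$ of each $\EE_e$. The tubes are open, so by Dini's argument finitely many of them suffice.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{decay}]
Write $\overline{\LE}=\frac12(\LE_{p-1}^T+\LE_{p+1}^T)$. Let $H_*\in\UU$ and $\delta\in(0,1)$. We will find $H'$ arbitrarily close to $H_*$ that satisfies the conclusion with $C\delta$ in place of $\delta$. This suffices, since $\delta$ is arbitrary.

\emph{Preparation.} Take $\epsilon$ so small that the ball of radius $C\epsilon$ about $H_*$ lies in $\UU$, and that $\overline{\LE}(\cdot,e)$ varies by less than $\delta$ on it for every $e\in I$. Let $m=m(\epsilon)$. By Lemma~\ref{per} and Proposition~\ref{fat}, there is a smooth $H\in\mathfrak P\setminus\mathfrak B(m,\delta)$ within $\epsilon$ of $H_*$.

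Let $I_0\subset I$ be the compact set of energies at which $\EE_e(H)$ is not dominated. Then $\mu_e(D_m(H))<\delta$ for $e\in I_0$. By Dini's argument we can choose $\psi$ in \eqref{f} with $\int\psi\,d\mu_e<\delta$ for all $e\in I_0$. The set
\[
I_1=\Big\{e\in I:\int\psi\,d\mu_e\geq\delta\Big\}
\]
is compact and disjoint from $I_0$. So $W_1=\bigcup_{e\in I_1}\EE_e(H)$ is dominated. Choose $Q\geq1$ such that on $W_1$ the maps $\Phi_H^t$, $t\geq0$, multiply slopes by at most $Q$.

\emph{The perturbation.} For each non-periodic $x$ as in Lemma~\ref{good}, fix a strategy of length $N_x\geq1/\delta$. Apply Lemma~\ref{realize} with $\Psi(S)=\log\|\wedge^p(\Phi^{N_x}(x)S)\|$. The inequalities in Lemma~\ref{good} are strict and the skeleton is compact. So, by \eqref{passage}, there is a flowbox $(\Sigma_x,N_x)$ such that, for every tame open $B\subset\Sigma_x$ and $\eta>0$, some perturbation of size $C\epsilon$ in the tube over $B$ has the following properties. We write $\Pi(y)$ for the linear map \eqref{passage}.
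\begin{itemize}
\item[(a)] For all $e\in I$,
\[
\int_B\log\|\wedge^p\Pi(y)\|\,d\nu_e(y)\leq\int_{\varphi^{(0,N_x)}(B)}f\,d\mu_e+\eta .
\]
\item[(b)] For every $y\in B\cap W_1$, the map $\Pi(y)$ takes vectors of slope $\leq Q$ to vectors of slope $\leq1/(2Q)$.
\end{itemize}
To obtain (b), we use Lemma~\ref{good}(2) and the continuity of the splitting when $H(x)\notin I_0$. When $H(x)\in I_0$, we take $\Sigma_x$ disjoint from $W_1$.

These flowboxes satisfy the hypothesis of Lemma~\ref{cover}, because $\varphi^{1/2}(z)$ is one of the points $x$ for $\mu_e$-almost every $z$. Take the resulting tubes and perturb in each of them, with the numbers $\eta$ adding up to less than $\delta$. The supports are disjoint, so we get a smooth $H'$ with $\|H'-H\|_{C^2}\leq C\epsilon$. Every orbit in $\EE_e(H')$ consists of passages through tubes, of bounded duration, and of segments of orbits of $H$ in $\EE_e(H)$.

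\emph{Energies in $I_1$.} Choose $T_1\geq1$ such that on $W_1$ the maps $\Phi_H^t$, $t\geq T_1$, multiply slopes by at most $1/2$. Cut each orbit of $H'$ in $\EE_e(H')$, at points outside the tubes, into segments of bounded length at least $T_1$. Each segment maps vectors of slope $\leq1$ to vectors of slope $\leq1/2$. This is clear if it contains no passage. Otherwise the slope is at most $Q$ on entering the first tube. By (b), it is then at most $1/(2Q)$ on leaving any tube, and at most $1/2$ between tubes and at the end. By (D4), $\EE_e(H')$ is dominated.

\emph{Energies in $I\setminus I_1$.} Define a bounded function $\phi$ on $\EE_e(H')$ as follows. Outside the tubes it equals $pC_0$. Along the passage starting at $y$ it equals $\log\|\wedge^p\Pi(y)\|$ divided by the duration of the passage. By submultiplicativity,
\[
\log\|\wedge^p\Phi_{H'}^t(z)\|\leq\int_0^t\phi(\varphi_{H'}^u(z))\,du+O(1).
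\]
So $\LE_p(H',e)$ is at most the integral of $\phi$. The invariant measure on $\EE_e(H')$ agrees with that of $H$ outside the tubes, and is the product of $\nu_e$ with time along the passages. Using (a), Lemma~\ref{cover} and $|f|\leq C$, we get
\[
\LE_p(H',e)\leq\sum_i\int_{B_i}\log\|\wedge^p\Pi\|\,d\nu_e+C\delta\leq\int_{\EE_e(H)}f\,d\mu_e+C\delta .
\]
Since $\int\psi\,d\mu_e<\delta$, the right-hand side is at most $\overline{\LE}(H,e)+C\delta$. By the choice of $\epsilon$, this is less than $\overline{\LE}(H',e)+C\delta$. The proof is complete.
\end{proof}

\end{document}
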